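\documentclass[oneside,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\Isom}{Isom}

\title{Quasi-isometry classes of $3$--manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify finitely generated $3$--manifold groups up to quasi-isometry, allowing boundary of any genus. Two manifolds with nontrivial characteristic decompositions have quasi-isometric groups exactly when there is a finite system of linear maps between their splitting annuli and tori that obeys four local rules. If no piece is an arithmetic manifold of finite volume, a finite procedure decides whether such a system exists. In particular, we obtain the quasi-isometry classification of finitely generated Kleinian groups.
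\end{abstract}

\maketitle

\section{Introduction}
\label{sec:Introduction}

The groups of $3$--manifolds have long been a test case for Gromov's program of classifying groups up to quasi-isometry. Papasoglu--Whyte \cite{PW} reduced the problem to one-ended groups. Schwartz \cite{Schwartz} showed that cusped hyperbolic manifolds of finite volume have quasi-isometric groups only when they are commensurable, and Kapovich--Leeb \cite{KL} showed that quasi-isometries preserve the torus decomposition. Behrstock--Neumann then classified graph manifolds \cite{BN08}, and later the other non-geometric manifolds of zero Euler characteristic, apart from those with too many arithmetic pieces \cite{BN12}.

When the boundary has a component of genus at least two, the manifold splits along annuli as well as tori. The class of groups that arise is quasi-isometrically rigid by Ha\"issinsky--Lecuire \cite{HaLe}, but to our knowledge its members have not been classified. The following theorem places no restriction on the genus of the boundary or on the pieces.

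\begin{thm}
\label{thm:main}
Let $M$ and $M'$ be compact, orientable, irreducible $3$--manifolds with incompressible or empty boundary, and with nontrivial characteristic decompositions. Then $\pi_1(M)$ and $\pi_1(M')$ are quasi-isometric if and only if there is a matching between $M$ and $M'$.
\end{thm}

A matching is a finite list of linear isomorphisms, each from the first homology of a splitting annulus or torus of $M$ to that of one of $M'$. Every entry must extend across the two adjacent pieces using only entries of the list. There is one extension rule for each kind of piece; see Section~\ref{sec:Matchings}. Usually the entries can be confined in advance to a finite set.

\begin{thm}
\label{thm:finite}
In Theorem~\ref{thm:main}, suppose that no piece of $M$ is an arithmetic hyperbolic manifold of finite volume. Then there is an explicit finite list that contains a matching whenever one exists. Repeatedly deleting the entries that do not extend leaves a nonempty list if and only if the groups are quasi-isometric.
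\end{thm}

With arithmetic pieces Theorem~\ref{thm:main} still holds, but we do not bound the size of a matching and we do not claim a decision procedure. Adding the manifolds that do not decompose gives the full list.

\begin{cor}
\label{cor:all}
A one-ended finitely generated $3$--manifold group belongs to exactly one of the following families, and groups in different families are not quasi-isometric.
\begin{enumerate}
\item Groups quasi-isometric to one of $\E^2$, $\Hyp^2$, $F_2\times\Z$, $\E^3$, $\mathrm{Nil}$, $\mathrm{Sol}$, $\Hyp^2\times\R$, and $\Hyp^3$.
\item Groups that are virtually the group of a non-closed hyperbolic manifold of finite volume with totally geodesic or empty boundary. These are quasi-isometric only if they are commensurable.
\item Groups that are virtually as in Theorem~\ref{thm:main}.
\end{enumerate}
Theorem~\ref{thm:finite} applies to every Kleinian group in the third family.
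\end{cor}

By \cite{PW}, the class of a group with infinitely many ends is determined by, and determines, the set of classes of its one-ended factors.

Matchings are modeled on the bisimulations of Behrstock--Neumann. The other close precedent is the work of Cashen--Martin \cite{CM} on JSJ decompositions whose cylinders have two-ended stabilizers. They showed that relative stretch factors across edges are quasi-isometry invariants, and for word hyperbolic $\pi_1(M)$ our theorem is what their theory gives when combined with the rigidity of Schottky sets \cite{BKM}. Their hypothesis on cylinders fails when an annulus meets a cusp or a Seifert piece. Further invariants then appear. For instance, the number of annuli on a torus fixes a scale on the fiber of an adjacent Seifert piece (Example~\ref{ex:density}).

Ha\"issinsky--Luo \cite{HaLu} recently announced a quasi-isometry classification of Kleinian groups, and they observed that quasi-isometries coarsely preserve the order of the annuli around a cusp. We use this observation in Lemma~\ref{lem:count}. The invariants listed in their preprint do not include stretch factors. Example~\ref{ex:stretch} shows that these cannot be omitted, even for convex cocompact groups.

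The proof of Theorem~\ref{thm:main} runs as follows. In each acylindrical piece we pinch the adjacent annuli to cusps, which forces a quasi-isometry to be a commensuration there. This rigidity, together with a count of annuli, makes the quasi-isometry linear along certain lines. Along the remaining lines we record only a sign, and the result is a matching. For the converse we realize each extension rule by a quasi-isometry of pieces and glue.

Section~\ref{sec:Decomposition} fixes notation for the characteristic decomposition, and Section~\ref{sec:Matchings} defines matchings. The rigidity statements are in Section~\ref{sec:Rigidity} and the flexibility statements are in Section~\ref{sec:Flexibility}. We prove Theorems \ref{thm:main} and~\ref{thm:finite} in Section~\ref{sec:Assembling}. Section~\ref{sec:Applications} contains the proof of Corollary~\ref{cor:all} and the examples.

\section{The characteristic decomposition}
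\label{sec:Decomposition}

Let $M$ be compact, orientable and irreducible, with incompressible or empty boundary and with $G=\pi_1(M)$ one ended. Assume $M$ is not a Sol manifold. The theory of Jaco--Shalen and Johannson \cite{JS,Johannson} provides a canonical family of essential annuli and tori in $M$. If the family is nonempty, we say that the decomposition is \emph{nontrivial}. We assume this until Section~\ref{sec:Applications}. After product regions are inserted or removed, the pieces are of four types.
\begin{itemize}
\item A \emph{rigid block} is an acylindrical pared manifold other than an $I$--bundle. Its parabolic locus consists of its splitting annuli and all of its boundary tori.
\item A \emph{surface block} is an $I$--bundle over a hyperbolic surface with boundary, attached along all of its lateral annuli.
\item A \emph{Seifert block} is Seifert fibered over a hyperbolic orbifold. It is attached along some of its boundary tori, and along vertical annuli in the others. It is \emph{closed} if all of its boundary tori are splitting tori, and \emph{open} otherwise.
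\item A \emph{joint} is a solid torus (rank one) or an $I$--bundle over a torus or Klein bottle (rank two).
\end{itemize}
Each splitting torus lies between a joint and a rigid or Seifert block. Each splitting annulus has a rigid or surface block on one side, and a joint or Seifert block on the other.

Let $X$ be the universal cover of $M$ and let $T$ be the dual tree. We write $X_v$ and $X_e$ for the vertex and edge spaces, and $G_v$ and $G_e$ for their stabilizers. An edge is a \emph{page} if it covers an annulus and a \emph{plane} if it covers a torus. A rank-two joint lifts to $\R^2\times I$. Each of its two sides carries either one plane or a periodic, possibly empty, family of parallel pages.

The decomposition is reduced in the following sense. Every vertex of $T$ has valence at least two. No rank-one joint of valence two lies between two surface blocks. At a rank-two joint, the fiber of an adjacent Seifert block is not parallel to a fiber or a page on the other side.

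Put $V_e=G_e\otimes\R$. For a joint $j$, put $V_j=A\otimes \R$, where $A\le G_j$ is free abelian of finite index. Then $V_e\subseteq V_j$ for each edge $e$ at $j$. We identify $X_e$ with $V_e$ and $X_j$ with $V_j$ by equivariant quasi-isometries with uniform constants. A map has \emph{slope $L$ along $e$} if its restriction to $X_e$ is at finite distance from an affine map $X_e\to X_{e'}$ with linear part $L$.

A \emph{direction} $c$ is a commensurability class of infinite cyclic subgroups that contains the group of a page or the fiber group of a Seifert block. It determines a one-dimensional vector space $W_c$, and a line in $X$ up to finite Hausdorff distance. Distinct edge groups at a rigid or surface block intersect trivially, and those at a Seifert block intersect in the fiber group. Hence each direction is the page or fiber direction of a unique joint or Seifert block. Its stabilizer therefore acts on $W_c$ by $\pm1$, and we fix a $G$--invariant family of norms on the spaces $W_c$. The fiber direction of a Seifert block $v$ is also written $W_v$.

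The \emph{base} of a surface or Seifert block $v$ is the universal cover of its base orbifold. The edges of a surface block correspond to the boundary lines of the base. The planes of a Seifert block correspond to some of the boundary lines, and to all of them exactly when it is closed. An orientation of the base orients each $V_e$ in the first case and each $V_e/W_v$ in the second.

\section{Matchings}
\label{sec:Matchings}

Let $M'$ be a second such manifold, with primed notation. A \emph{pairing} is a triple $(e,e',L)$ in which $e$ and $e'$ are edges of $T$ and $T'$ whose endpoints have the same two types, and $L\colon V_e\to V_{e'}$ is a linear isomorphism. The group $G\times G'$ acts on pairings. An orbit is the same thing as an isomorphism between the real first homology groups of two splitting surfaces with corresponding sides.

For rigid blocks $v$ and $v'$, a \emph{commensuration} is an isomorphism $\phi$ between finite index subgroups of $G_v$ and $G_{v'}$ that matches the edge groups up to finite index. It induces a bijection $e\mapsto \phi e$ of edges and linear maps $\phi_*\colon V_e\to V_{\phi e}$. We identify commensurations that agree on a finite index subgroup.

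\begin{defn}[Local models]
\label{defn:local}
Let $v$ and $v'$ be vertices of the same type. A set $\cS$ of pairings between edges at $v$ and edges at $v'$ is a \emph{local model} if every edge at $v$ and every edge at $v'$ occurs in a member of $\cS$, and the appropriate rule below holds.
\begin{itemize}
\item[(R)] \emph{Rigid blocks.} There is a commensuration $\phi$ with $\cS=\{(e,\phi e,\phi_*)\}$.
\item[(F)] \emph{Surface blocks.} The two bases can be oriented so that every $L$ in $\cS$ preserves orientation.
\item[(S)] \emph{Seifert blocks.} All maps $L$ in $\cS$ restrict to the same isomorphism $\lambda\colon W_v\to W_{v'}$. The blocks are both open or both closed. If they are closed, the bases can be oriented so that all induced maps $V_e/W_v\to V_{e'}/W_{v'}$ preserve orientation.
\item[(J)] \emph{Joints.} There are an isomorphism $\Lambda\colon V_v\to V_{v'}$ and a bijection $\sigma$ of edges with $\cS=\{(e,\sigma e,\Lambda|V_e)\}$, and the Hausdorff distances between $\Lambda(X_e)$ and $X_{\sigma e}$ are bounded independently of $e$.
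\end{itemize}
\end{defn}

\begin{defn}[Matchings]
A \emph{matching} is a nonempty union $\cR$ of finitely many orbits of pairings such that, at each of its two ends, every member of $\cR$ belongs to a local model contained in $\cR$.
\end{defn}

Rule (J) mentions infinitely many pages when the rank is two, but it amounts to a finite system of linear inequalities. Fix $\Lambda$ and a page direction $c$ at $v$, carried by $\Lambda$ to a page direction $c'$. Under the translation subgroups, the pages in these directions fall into finitely many orbits $I$ and $I'$. Use $\Lambda$ to regard all of them as arithmetic progressions in the line $V_v/W_c$. The orbits $I$ have a common density $\delta$, and the orbits $I'$ have a common density $\delta'$. An invariant set of pairings allows either all pairs in $I\times I'$ or none.

\begin{lem}
\label{lem:transport}
There is a bijection of bounded displacement between the two families of pages, using only allowed pairs, if and only if there are numbers $x_{II'}\ge0$ that vanish on the forbidden pairs and satisfy $\sum_{I'}x_{II'}=\delta$ and $\sum_I x_{II'}=\delta'$. In that case, the bijection can be chosen to contain any one allowed pair.
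\end{lem}

\begin{proof}
Given a bijection, count the pairs of each kind in $[-n,n]$, divide by $2n$, and take a subsequential limit. Conversely, if the system is solvable then $\delta/\delta'$ is rational, so it has a solution in rational multiples of $\delta$. Split each progression into periodic subsets of densities $x_{II'}$, and match corresponding subsets in order. For the last claim, note that a progression with one point deleted is in bijection with the whole progression with bounded displacement.
\end{proof}

\section{Rigidity}
\label{sec:Rigidity}

In this section we collect what a quasi-isometry is forced to preserve. Both propositions are assembled from known results.

\begin{prop}
\label{prop:tree}
A quasi-isometry $\Phi\colon X\to X'$ induces a type-preserving isomorphism $T\to T'$, written $v\mapsto v'$ and $e\mapsto e'$. It carries each vertex space, edge space and Seifert fiber within uniformly bounded Hausdorff distance of the corresponding object in $X'$.
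\end{prop}

\begin{proof}
A \emph{cluster} is a component of the subgraph of $T$ spanned by the Seifert blocks and the rank-two joints. Its stabilizer is virtually $\Z^2$, virtually $F_n\times\Z$, or a non-geometric graph manifold group, according as it contains no Seifert block, one, or more. These three kinds of group are pairwise not quasi-isometric. A quasi-isometry between clusters preserves the Seifert blocks and their adjacency \cite{KL} and also their fibers \cite{KKL}, with constants that depend only on its own.

Either $T$ is a single cluster, or $G$ is hyperbolic relative to the cluster stabilizers and the remaining rank-two cusp groups \cite{Dahmani,BW}. None of these subgroups is itself relatively hyperbolic. By \cite{BDM}, the same alternative holds for $G'$, and $\Phi$ uniformly preserves peripheral cosets. If $T$ is a single cluster we are done. Otherwise $\Phi$ extends to a quasi-isometry of cusped spaces, and so induces a homeomorphism of Bowditch boundaries \cite{HeHr}.

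Let $T_0$ be obtained from $T$ by collapsing each cluster to a vertex. It is the canonical JSJ tree of cylinders for elementary splittings relative to the peripheral subgroups, in the sense of \cite{GL}. This is the algebraic form of the characteristic submanifold theorem: the enclosing property makes the edge groups universally elliptic, the surface blocks are quadratically hanging, and an acylindrical pared manifold has no elementary splitting relative to its cusps. By Haulmark--Hruska \cite{HaHr}, this tree is dual to the cut points and the inseparable exact cut pairs of the boundary. So $\Phi$ induces an isomorphism $T_0\to T_0'$ that matches the limit sets of the vertex groups.

A non-peripheral vertex group is relatively quasiconvex. Its vertex space is therefore, up to uniformly bounded Hausdorff distance, the set of points of $X$ near geodesics with both ends in its limit set. Thus $\Phi$ uniformly preserves the vertex spaces of $T_0$, and hence also their coarse intersections, the edge spaces. Surface blocks are distinguished from rigid blocks because their boundaries relative to their cusp and edge groups are circles.

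Finally, we recover $T$ inside a cluster that contains a Seifert block. A plane of $T_0$ is attached through a joint of valence two to the unique Seifert block that coarsely contains it. A parallel class of pages that is parallel to a fiber is attached to the block with that fiber. Any other parallel class is attached to a joint whose vertex space is coarsely the union of these pages, and this joint is adjacent to the unique Seifert block that coarsely contains it. Each of these descriptions is preserved by $\Phi$.
\end{proof}

A coarse equivalence of geodesic spaces is a quasi-isometry. So $\Phi$ restricts, up to bounded error, to quasi-isometries $X_v\to X_{v'}$ with uniform constants.

We now pinch the annuli of a rigid block $v$. By Thurston's hyperbolization theorem (see \cite{Kapovich}), the block has a hyperbolic structure of finite volume with totally geodesic or empty boundary, whose cusps form the parabolic locus. Let $C_v\subseteq\Hyp^3$ be its universal cover. We may take $X_v$ to be $C_v$ with an invariant family of horoballs removed. If $C_v\neq\Hyp^3$, its limit set is a \emph{Schottky set}, the complement of a union of at least three disjoint open round discs. It has measure zero, since $G_v$ is geometrically finite. For arguments of the following kind, see also \cite{Frigerio,HaLe}.

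\begin{prop}
\label{prop:rigid}
Let $v$ and $v'$ be rigid blocks. Let $f\colon X_v\to X_{v'}$ be a $(K,K)$--quasi-isometry that matches the edge spaces bijectively, up to Hausdorff distance $K$.
\begin{enumerate}
\item The map $f$ is at finite distance from an isometry $g\colon C_v\to C_{v'}$, and conjugation by $g$ is a commensuration $\phi$. In particular, $f$ has slope $\phi_*$ along each edge.
\item For fixed $K$, these commensurations lie in finitely many orbits under $G_v\times G_{v'}$.
\item If $G_v$ is not an arithmetic lattice, then all commensurations from $v$ to $v'$ lie in finitely many orbits.
\end{enumerate}
\end{prop}

\begin{proof}
The map $f$ uniformly preserves the horospherical boundary components. This holds by hypothesis in rank one and by \cite{DS} in rank two. In the upper half-space model, a cusp region of $C_v$ has the form $E\times[1,\infty)$, where $E$ is a Euclidean strip or plane. Following \cite{Schwartz}, extend $f$ over it by $(x,t)\mapsto(f(x),t)$. The result is a quasi-isometry $C_v\to C_{v'}$ with constants depending only on $K$ and the blocks. It induces a quasisymmetric homeomorphism of limit sets.

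If one limit set is the sphere, then so is the other, and both groups are non-uniform lattices. By Schwartz's theorem \cite{Schwartz}, the boundary map is a M\"obius transformation $g$ that commensurates them. Otherwise we apply the theorem of Bonk--Kleiner--Merenkov that a quasisymmetry from a Schottky set of measure zero onto a Schottky set is the restriction of a M\"obius transformation $g$ \cite{BKM}. In this case $\Isom(C_v)$ is discrete, since it permutes the locally finite family of boundary planes. As $C_v/G_v$ has finite volume, $G_v$ has finite index in $\Isom(C_v)$. The same holds for $v'$, so again $g$ commensurates the groups.

Each point of $X_v$ is uniformly close to the center of an ideal triangle in $C_v$. Hence $f$ is at bounded distance from $g$, which proves (1).

For (2), use the group actions to arrange that $f$ sends a basepoint near a basepoint. Three fixed cusps then go to cusps whose horospheres are within a bounded distance of the basepoint. There are finitely many of those, and the images of three points leave only two choices for $g$.

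For (3), every commensuration induces a map $f$ as above, so it is conjugation by an isometry. Two such isometries differ by an element of $\Isom(C_v)$ that commensurates $G_v$. These elements form a group containing $G_v$ with finite index. We saw this above when $C_v\ne\Hyp^3$, and for a non-arithmetic lattice it is Margulis's theorem \cite{Margulis}.
\end{proof}

\section{Flexibility}
\label{sec:Flexibility}

The goal of this section is to realize local models by quasi-isometries. The main step concerns surfaces. Closely related statements appear in \cite{BN08,BN12,CM}; we prove the version that we need.

Let $Y$ be the tree dual to the Farey tessellation of the disc. For each ideal vertex $p$, called a \emph{Farey point}, the triangles with a corner at $p$ form a line $\ell_p\subset Y$. Orient these lines using the orientation of the disc, and parametrize them by arclength. If $F$ is the group of a compact oriented hyperbolic surface with nonempty boundary, an ideal triangulation of the interior gives a free cocompact action of $F$ on $Y$. The universal cover of the surface is equivariantly quasi-isometric to $Y$, and its oriented boundary lines correspond to the lines $\ell_p$.

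\begin{lem}
\label{lem:flex}
Let $F$ and $F'$ act in this way on two copies $Y$ and $Y'$ of the tree. Let $R$ be a finite set of triples $(I,I',\alpha)$, where $I$ and $I'$ are orbits of Farey points and $\alpha>0$. Suppose every orbit on each side occurs in $R$.

Then there are a quasi-isometry $f\colon Y\to Y'$ and a bijection $p\mapsto p'$ of Farey points with the following property. For each $p$ there is $(I,I',\alpha)\in R$, with $p\in I$ and $p'\in I'$, such that $f|\ell_p$ is uniformly close to an affine map $h_p\colon\ell_p\to\ell_{p'}$ of slope $\alpha$. One such pair $p_0,p_0'$ and its triple may be prescribed.
\end{lem}

\begin{proof}
A \emph{bay} is an open counterclockwise arc $(p,q)$ between distinct Farey points. Its \emph{width} is the distance from $\ell_p$ to $\ell_q$. Its \emph{mouth} is the path of triangles crossed by the chord $pq$. If $pq$ is a Farey edge, we take the mouth to be the triangle on that edge whose third corner is in $(p,q)$. The first and last triangles of the mouth are its \emph{feet} at $p$ and $q$. The corners of the mouth that lie in $(p,q)$ form the \emph{shore} $a_1,\dots,a_k$, listed in order. Consecutive terms of $p,a_1,\dots,a_k,q$ are Farey neighbors, and $k$ is at most the width plus one.

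Let $t_0$ be the foot at $p$, and let $t_1,t_2,\dots$ be the subsequent triangles of $\ell_p$ on the side of the bay. The side of $t_i$ opposite $p$ cuts off an open arc $P_i\subset(p,a_1)$, called a \emph{pocket}. Define pockets $Q_i\subset(a_k,q)$ likewise. Every orbit of Farey points is dense in the circle, and there are finitely many orbits of Farey edges. So there is an integer $D$ such that each pocket contains, from every orbit, a point $u$ with $\ell_u$ within distance $D$ of the triangle defining the pocket. Call such a point \emph{shallow}.

Choose an integer $A$ with $1/A\le\alpha\le A$ for all slopes in $R$, and put
\[
  W=2D+4A^2+1,\qquad E=3W(A+1),\qquad N=AE+W+2.
\]
We match Farey points inductively, choosing $h_p$ when $p$ is matched. Bays $(p,q)$ and $(p',q')$ with matched endpoints are \emph{in step} if both have width at most $W$, and $h_p$ and $h_q$ carry the feet of the first within distance $E$ of the feet of the second. To start, match $p_0$ with $p_0'$, and match shallow points $q_0$ and $q_0'$ in pockets at these points. Choose the affine maps to carry feet to feet. The bays $(p_0,q_0)$ and $(q_0,p_0)$ are then in step with their partners.

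\textbf{Claim:} Two bays that are in step can be subdivided into a bounded number of pairs of bays that are in step.

Let the shores be $a_1,\dots,a_k$ and $b_1',\dots,b_l'$. We match two lists in order:
\begin{gather*}
 u_N,\dots,u_1,\ a_1,\dots,a_k,\ b_1,\dots,b_l,\ w_1,\dots,w_N \quad\text{in }(p,q),\\
 u'_N,\dots,u'_1,\ a'_1,\dots,a'_k,\ b'_1,\dots,b'_l,\ w'_1,\dots,w'_N \quad\text{in }(p',q').
\end{gather*}
All points other than the two shores will be shallow points of distinct pockets. Their orbits can be chosen freely, so we can arrange that each matched pair is permitted by a triple of $R$. Put $a_i'$ in $P'_{k+1-i}$ and $b_i$ in $Q_i$.

Put $u_i$ in $P_{2Ai}$. If $h_p$ has slope $\alpha$, it carries $t_{2AN}$ within distance one of some $t'_m$ with $|m-2\alpha AN|\le E+1$. The choice of $N$ gives $N\le m-k\le 4A^2N$. So there are integers $k=m_0<m_1<\dots<m_N=m$ with gaps at most $4A^2$, and we put $u_i'$ in $P'_{m_i}$. Choose the points $w_i'$ and $w_i$ in the same way, exchanging the two trees and using $h_q^{-1}$.

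All the new bays have width at most $W$. The new feet at $p$ and $p'$ are $t_{2AN}$ and $t'_m$, so the condition at $p$ holds, and so does the condition at $q$. A new point $r$ is an endpoint of two new bays, and their feet at $r$ are within distance $3W$ of each other. Indeed, if $r$ is shallow, both are within distance one of the point of $\ell_r$ nearest the old mouth. If $r$ is on the shore, both are within $D+2$ of the old mouth. The same holds for $r'$. Choose $h_r$ to match one pair of feet exactly. The error at the other pair is at most $E$, which proves the claim.

Iterating gives a tree $\cB$ of bounded valence, whose vertices are the pairs of bays constructed. Each pair is joined to those that subdivide it, and the two initial pairs are joined to each other. Choosing a triangle in each mouth defines maps $\mu\colon\cB\to Y$ and $\mu'\colon\cB\to Y'$.

\textbf{Claim:} Every Farey point is matched, and $\mu$ and $\mu'$ are quasi-isometries.

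By symmetry we consider only $Y$. The map $\mu$ is Lipschitz by construction. Because widths are bounded, each triangle meets a bounded number of our chords. The chords do not cross. So the chords of all but two vertices on the path from $B_1$ to $B_2$ in $\cB$ meet any geodesic segment joining the chords of $B_1$ and $B_2$. The number of triangles that such a segment crosses is at most $d(\mu B_1,\mu B_2)$ plus a constant. Hence $\mu$ is a quasi-isometric embedding.

An unmatched point $r$ would lie in an infinite nested sequence of bays. A geodesic ray from the first chord to $r$ would cross all of their chords. This is impossible, as the ray meets only finitely many triangles. Finally, the feet at $p$ of the bays with endpoint $p$ run to both ends of $\ell_p$ with uniformly bounded gaps. So $\mu$ is coarsely onto, and the claim follows.

Let $f$ be the composition of a coarse inverse of $\mu$ with $\mu'$. Since all pairs are in step, $f$ is uniformly close to $h_p$ at the feet at $p$, and hence on all of $\ell_p$.
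\end{proof}

\begin{lem}
\label{lem:shear}
For any bounded family of real numbers $\beta_p$, there is a Lipschitz function $s\colon Y\to\R$ whose restriction to each $\ell_p$ is uniformly close to an affine function of slope $\beta_p$.
\end{lem}

\begin{proof}
Choose a root of $Y$. Each edge lies on two of the lines. Assign it to the line nearer the root, breaking ties arbitrarily. Each line receives all of its edges except at most the two at its vertex nearest the root. Give $s$ slope $\beta_p$ on the edges assigned to $\ell_p$.
\end{proof}

\begin{prop}
\label{prop:realize}
Let $\cR$ be a matching, let $(e,e',L)\in\cR$, and let $v$ and $v'$ be corresponding endpoints of $e$ and $e'$. There are a quasi-isometry $f\colon X_v\to X_{v'}$ and a bijection $\sigma$ from the edges at $v$ to those at $v'$ with the following properties. Along each edge $d$, the map $f$ has a slope $L_d$ with $(d,\sigma d,L_d)\in\cR$, and the error is bounded independently of $d$. Moreover, $\sigma e=e'$ and $L_e=L$.
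\end{prop}

\begin{proof}
Choose a local model $\cS\subseteq\cR$ containing $(e,e',L)$. For joints take $f=\Lambda$. For rigid blocks take any $\phi$--equivariant quasi-isometry; the error is uniform because the domain of $\phi$ has finitely many orbits of edges.

For surface blocks, let $F$ and $F'$ be the subgroups that preserve the orientations of the bases. Choose finitely many members of $\cS$, including the given one, in which all orbits of edges under these subgroups occur. They define a set $R$ as in Lemma~\ref{lem:flex}. Since $\cR$ is invariant, the lemma gives the required map.

For Seifert blocks, choose finite index subgroups $F\times\Z$ and $F'\times\Z$, where $F$ and $F'$ are groups of oriented surfaces. Identify $X_v$ with $Y\times\R$ and $X_{v'}$ with $Y'\times\R$. Again choose a finite set $\cS_0\subseteq\cS$ that contains the given pairing and meets every orbit of edges under these subgroups. In these coordinates, a pairing of planes has the form
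\[
   (x,t)\mapsto(\alpha x,\ \beta x+\lambda t).
\]
If the blocks are closed, orient the bases as in (S), so that every $\alpha$ is positive. Lemma~\ref{lem:flex} gives a map $f_0\colon Y\to Y'$, and assigns a translate of a member of $\cS_0$ to each line. Apply Lemma~\ref{lem:shear} to the corresponding numbers $\beta$. Then
\[
   f(y,t)=\bigl(f_0(y),\ \lambda t+s(y)\bigr)
\]
is a quasi-isometry with the required slopes.

If the blocks are open, we must first make the numbers $\alpha$ positive. Replace $F$ and $F'$ by the groups of the mod $2$ homology covers. The deck groups are not cyclic, so each old orbit of planes splits into at least two new orbits. Some boundary component of each surface does not correspond to a plane. Hence the boundary components that do are represented by part of a free basis. Twisting the action on $Y$ by the automorphism that inverts some of these basis elements reverses the orientations of the corresponding lines, and of no other planes. Do this on both sides so that each old orbit contains new orbits of both orientations, and so that $L$ has $\alpha>0$. Now every new orbit of planes occurs in a translate of a member of $\cS_0$ with $\alpha>0$ and with the same $\lambda$. Allow the remaining boundary lines to be paired with each other, with $\alpha=1$ and $\beta=0$, and define $f$ as before.

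It remains to pair the pages of open blocks. The map $f$ has slope $\lambda$ on every fiber, and each old orbit of pages projects to a coarsely dense, uniformly locally finite subset of $Y$ or $Y'$. Divide each such orbit into coarsely dense parts, one for each member of $\cS_0$ in which the orbit occurs. If $e$ is a page, put $e$ and $e'$ in the parts that belong to the given pairing. By Whyte's theorem \cite{Whyte}, a quasi-isometry between non-amenable uniformly discrete spaces of bounded geometry is at bounded distance from a bijection. Apply this to $f_0$ on each pair of corresponding parts. If $e$ is a page, one transposition ensures that $\sigma e=e'$.
\end{proof}

\section{Assembling the classification}
\label{sec:Assembling}

We need one more source of rigidity, which comes from counting pages.

\begin{lem}[\emph{cf.}\ \cite{HaLu}]
\label{lem:count}
Let $\Phi\colon X\to X'$ be a quasi-isometry, and let $j$ be a rank-two joint with pages in direction $c$. The induced map $V_j/W_c\to V_{j'}/W_{c'}$ is at finite distance from a linear map that carries the density of these pages to the density of their images.
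\end{lem}

\begin{proof}
Number the pages of each family by $\Z$ in order of position, so that position is a linear function of the index up to bounded error. By Proposition~\ref{prop:tree}, $\Phi$ induces a bijective quasi-isometry $\sigma\colon\Z\to\Z$. The set $\sigma([0,n])$ differs from the interval between $\sigma(0)$ and $\sigma(n)$ by a bounded number of points. Counting gives $\sigma(n)=\pm n+O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textbf{Claim:} A matching gives a quasi-isometry.

Apply Proposition~\ref{prop:realize} at both ends of one pairing from each orbit in $\cR$, and translate the resulting maps. As there are finitely many orbits, the proposition holds for all of $\cR$ with uniform constants.

Start with one such map $f_v$ and work outward in $T$. Suppose $f_v$ has slope $L$ along an edge $e$ leading to a new vertex $w$, with $(e,e',L)\in\cR$. Choose $f_w$ realizing this pairing at its other end. The restrictions of $f_v$ and $f_w$ to $X_e$ are uniformly close to affine maps that differ by a translation. The group $G_{e'}$ acts cocompactly on $X_{e'}$ and fixes the pairing. After composing $f_w$ with one of its elements, the two restrictions are uniformly close.

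The edge bijections assemble to an isomorphism $T\to T'$, and the maps $f_v$ assemble to a map $X\to X'$. Distinct edge spaces are uniformly separated, so this map is coarsely Lipschitz. The coarse inverses of the $f_v$ assemble in the same way to a coarsely Lipschitz coarse inverse.

\textbf{Claim:} A quasi-isometry gives a matching.

Let $\Phi$ be a quasi-isometry. By Proposition~\ref{prop:tree}, it induces a bijection $c\mapsto c'$ of directions. Call $c$ \emph{pinned} if either
\begin{enumerate}
\item[(a)] $W_c\subseteq V_e$ for an edge $e$ at a rigid block, or
\item[(b)] $W_c\subset V_j$ for a rank-two joint $j$ with pages in a different direction.
\end{enumerate}
On the line of a pinned direction, $\Phi$ is at finite distance from a unique linear map $\lambda_c\colon W_c\to W_{c'}$. This follows from Proposition~\ref{prop:rigid}(1) in case (a) and from Lemma~\ref{lem:count} in case (b). If $c$ is not pinned, let $\lambda_c$ be the linear isometry that acts on the two ends of the line as $\Phi$ does. The norms $|\lambda_c|$ take finitely many values, by Proposition~\ref{prop:rigid}(2) and because there are finitely many orbits of joints.

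Next we define $\Lambda_j\colon V_j\to V_{j'}$ for each joint $j$. In rank one it is $\lambda_c$. In rank two there are three cases.
\begin{enumerate}
\item A plane joins $j$ to a rigid block. Let $\Lambda_j$ be the slope of $\Phi$ along that plane.
\item There is no such plane, and the two sides of $j$ give distinct directions $c$ and $d$. Let $\Lambda_j=\lambda_c\oplus\lambda_d$.
\item All edges at $j$ are pages in one direction $c$. Let $\Lambda_j$ be any extension of $\lambda_c$ that induces the linear map of Lemma~\ref{lem:count} on the quotient.
\end{enumerate}
These cases are exhaustive because the decomposition is reduced. In each case $\Lambda_j$ restricts to $\lambda_c$ on every direction in $V_j$. It also induces the map of Lemma~\ref{lem:count} transverse to each family of pages. In case (2) this holds because the other direction is pinned by (b).

Let $L_e=\lambda_c$ if $e$ is a page in direction $c$, and let $L_e=\Lambda_j$ if $e$ is a plane at the joint $j$. Let $\cR$ be the union of the orbits of the pairings $(e,e',L_e)$. The pairings of pages lie in finitely many orbits, since each is determined by its two edges, a norm and a sign. Planes occur only in cases (1) and (2). They give finitely many orbits by Proposition~\ref{prop:rigid}(2) in the first case, and by the finiteness of the set of norms in the second.

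It remains to check that the pairings $(e,e',L_e)$ at each vertex $v$ form a local model. We have just verified rule (J). At a rigid block each $L_e$ is the slope of $\Phi$, so rule (R) follows from Proposition~\ref{prop:rigid}(1).

At a surface or Seifert block, $\Phi$ induces a quasi-isometry of bases, and hence a homeomorphism of the Cantor sets at infinity. It preserves the pairs of endpoints of those boundary lines that correspond to edges. Identify the two points of each such pair. The quotient is a circle for a surface block or a closed Seifert block, and is disconnected for an open Seifert block. So open blocks correspond to open blocks. In the other cases, orient the bases so that the homeomorphism of circles preserves orientation. Each endpoint of a boundary line is approached by the Cantor set from only one side, so $\Phi$ then preserves the orientation of every boundary line. By construction, the maps $L_e$ act on these lines with the same signs as $\Phi$. At a Seifert block they all restrict to $\lambda_c$ on the fiber direction $c$. This proves (F) and (S).
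\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
By Proposition~\ref{prop:rigid}(3), there are finitely many orbits of commensurations between rigid blocks of $M$ and $M'$. Let $\Theta$ consist of the number $1$, the factors by which these commensurations stretch directions, and the factors that match page densities as in (b) above. This is a finite set. Let $\cU$ consist of the following pairings:
\begin{itemize}
\item pairings of pages with norm in $\Theta$;
\item pairings of planes induced by a commensuration of rigid blocks attached by planes to their joints;
\item pairings of planes that carry two distinct directions to two directions, with norms in $\Theta$.
\end{itemize}
Then $\cU$ has finitely many orbits, and it contains the matching constructed above from any quasi-isometry.

Repeatedly delete an orbit that, at one of its ends, lies in no local model contained in the current set. No member of a matching contained in $\cU$ is ever deleted. If the final set is nonempty, it is a matching.

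Each test involves a finite amount of data. For (R), there are finitely many commensurations to try, each with finitely many orbits of edges. For (F) and (S), take all current pairings with the same sign and the same fiber map as the given one, where these are required, and check that every edge occurs. For (J), the map $\Lambda$ is determined by one or two current pairings, except in case (3). In that case only its restriction to $W_c$ and its scale on the quotient matter, and the scale is fixed by the total densities. Lemma~\ref{lem:transport} then decides whether $\sigma$ exists.
\end{proof}

\section{Applications}
\label{sec:Applications}

We first account for the manifolds that do not decompose.

\begin{proof}[Proof of Corollary~\ref{cor:all}]
By Scott's core theorem \cite{Scott} and the sphere and loop theorems, the group is virtually $\pi_1(M)$ for a compact, orientable, irreducible $M$ with incompressible or empty boundary. Suppose $M$ has no nontrivial decomposition. By geometrization it is Seifert fibered, Sol, closed hyperbolic, an $I$--bundle over a closed surface, or a single rigid block with nonempty boundary. The first four cases give the eight classical classes in family (1). The last gives family (2), where Proposition~\ref{prop:rigid} applies with no edges and recovers the results of \cite{Schwartz,Frigerio,BKM}.

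Groups in families (2) and (3) have cut points in their asymptotic cones \cite{KKL,DS}. Groups in family (1) do not \cite{DS}, except for those quasi-isometric to $\Hyp^2$ or $\Hyp^3$. Graph manifold groups are not relatively hyperbolic \cite{BDM}. For all the remaining groups, the Bowditch boundary used in Proposition~\ref{prop:tree} is a quasi-isometry invariant, together with its parabolic points. In family (1) it is a circle or sphere without parabolic points. In family (2) it is a Schottky set, or a sphere with parabolic points. In family (3), and only there, it has a cut point or an inseparable cut pair.

A finitely generated Kleinian group is virtually torsion free, so it is virtually the group of an atoroidal manifold. A nontrivial decomposition of such a manifold has no splitting tori, and hence no piece whose group is a lattice.
\end{proof}

The two examples below isolate the two reasons for which a direction can be pinned.

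\begin{exmp}[Densities]
\label{ex:density}
Let $\Sigma$ be a torus with two holes. To the $i$th boundary torus of $\Sigma\times S^1$ attach $n_i\ge1$ copies of a thickened one-holed torus, along disjoint annuli parallel to $\partial\Sigma$. Call the result $M(n_1,n_2)$. Its pieces are one closed Seifert block, two rank-two joints, and $n_1+n_2$ surface blocks. The tree $T$, with its vertex types, does not depend on $(n_1,n_2)$.

Consider a matching with $M(n_1',n_2')$, and let $\lambda$ be the fiber map in a local model at the Seifert block. If joint $i$ is paired with joint $k$, then rule (J) gives $|\lambda|=n_i/n_k'$. Every edge occurs in the local model, so $\{n_1,n_2\}=|\lambda|\cdot\{n_1',n_2'\}$. Conversely, $M(mn_1,mn_2)$ is an $m$--fold cover of $M(n_1,n_2)$. Thus the unordered ratio $n_1:n_2$ is a complete quasi-isometry invariant in this family, although there are no rigid blocks.
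\end{exmp}

\begin{exmp}[Stretch factors]
\label{ex:stretch}
Let $(N,A)$ be an acylindrical pared manifold, with $N$ a handlebody and $A$ a single annulus. Take a finite regular cover in which the elevations of $A$ have degree $d$. By residual finiteness, infinitely many values of $d$ occur. Glue a copy of $(N,A)$ to each elevation, respecting the orientations of the cores. The result $M_d$ is the manifold of a convex cocompact Kleinian group.

All blocks of all the $M_d$ have the same pinched universal cover $C$, and $\Isom(C)$ is transitive on its cusps. Measure translation lengths at the cusps of $C$ on an $\Isom(C)$--invariant family of horospheres. At each joint of $M_d$, the lengths of the core in the two adjacent blocks are in the ratio $d:1$. Commensurations preserve these lengths by Proposition~\ref{prop:rigid}. So rules (R) and (J) show that different values of $d$ give groups that are not quasi-isometric.

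On the other hand, $\partial\pi_1(M_d)$ is the compactified tree of copies of the Cantor set $\partial\pi_1(N)$, glued in pairs along the oriented endpoint pairs of the conjugates of the core \cite{Dahmani,CM}. This space does not depend on $d$. It contains no Sierpi\'nski carpet, because a carpet has no cut pair and would have to lie in one of the Cantor sets. So one homeomorphism type of carpet-free limit set accounts for infinitely many quasi-isometry classes. This is the mechanism found by Cashen--Martin \cite{CM}, and it shows that stretch factors must be added to the invariants in \cite{HaLu}.
\end{exmp}

\end{document}
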